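# Rigidity of Witt equivalence for finitely generated fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gładki and Marshall proved that a Witt equivalence between function fields over global fields induces a bijection between most of their Abhyankar valuations. We prove that, in characteristic ≠ 2 and Kronecker dimension at least two, every such equivalence is induced by an isomorphism of perfect closures. In particular, a function field of positive transcendence degree over a number field is determined, among finitely generated fields, by its Witt ring.

## 1. Introduction

Write $[a]$ for the square class of $a$. A *Witt equivalence* $\alpha:K\to L$ is a group isomorphism $K^*/K^{*2}\to L^*/L^{*2}$ preserving $[-1]$ and the value sets of binary forms, that is, an isomorphism of quadratic hyperfields. One exists if and only if the Witt rings $W(K)$ and $W(L)$ are isomorphic (Harrison; see [GM1, Prop. 3.2]).

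The *Kronecker dimension* $\dim K$ is the transcendence degree over the prime field, plus one in characteristic zero. We write $K^i$ for the perfect closure. In odd characteristic $p$ we have $[a^p]=[a]$, so purely inseparable extensions are Witt equivalences.

### Previous results

- Global fields (dimension one) are classified up to Witt equivalence in [PSCL]. Number fields of a given degree fall into finitely many classes.
- In characteristic 2 and dimension at least two, Witt equivalent finitely generated fields are isomorphic ([BM]; see [GM1, Rem. 7.11]).
- In the other characteristics, the best general result I know is the correspondence of Abhyankar valuations [GM1, Thm. 7.5], recalled in Theorem 2.1. It shows, for instance, that for a number field $k$ the Witt ring of $k(x_1,\dots,x_n)$ determines the Witt class of $k$ and the 2-rank of its class group. The sequel [GM2] treats conics. It leaves open whether conics over $\mathbb Q$ give infinitely many Witt classes.
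- Over *algebraically closed* constant fields, the 2026 preprint [OAI] reconstructs function fields of transcendence degree at least two from mod-$\ell$ Milnor K-theory, including $\ell=2$. It follows work of Bogomolov–Tschinkel [BT], Pop, and Topaz [To]. It does not cover finitely generated fields, since a Witt equivalence has no a priori extension to larger constant fields, and it excludes curves.
- Over finite fields, Cadoret and Pirutka [CP] reconstruct function fields from the much richer *integral* Milnor K-ring.

### New results

**Theorem 1.1.** *Let $K,L$ be finitely generated fields with $\operatorname{char}K\ne2$ and $\dim K\ge2$. Every Witt equivalence $K\to L$ is induced by a field isomorphism $K^i\to L^i$. This isomorphism is unique in characteristic zero, and unique up to powers of Frobenius otherwise.*

Thus $W(K)\cong W(L)$ if and only if $K^i\cong L^i$. The bound on the dimension is sharp. Together with the known cases, this classifies all finitely generated fields up to Witt equivalence.

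Transporting valuations along the isomorphism removes both restrictions in the theorem of Gładki and Marshall.

**Corollary 1.2.** *In this situation the bijection of [GM1, Thm. 7.5] extends canonically to all valuations, including non-Abhyankar valuations and those with finite residue field of characteristic 2. Corresponding valuations of $K^i$ and $L^i$ have isomorphic value groups and residue fields.*

The next corollary answers the three questions in [GM1, §8] and Questions 1–3 of [GM2].

**Corollary 1.3.**

1. *A Witt equivalence between function fields of positive transcendence degree over number fields induces an isomorphism of their constant fields.*
2. *For all $m\ge2$ and $n\ge1$ there are infinitely many Witt inequivalent fields $k(x_1,\dots,x_n)$ with $[k:\mathbb Q]=m$. Over every number field there are infinitely many Witt inequivalent function fields of conics.*
3. *There are Witt inequivalent fields $K,L$ with $K(x)\cong L(x)$.*

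*Proof.* Parts 1 and 2 follow at once, since there are infinitely many number fields of each degree $m\geq 2$ and infinitely many conics over each number field. By [BCSS] there is a stably rational, nonrational variety over $\mathbb Q$. Hence there is a nonrational $K/\mathbb Q$ with $K(x)$ rational. Take $L$ rational of the same dimension. ∎

Part 3 can also be deduced from [OAI] by working over $\mathbb C$.

### Method

In dimension two we show that the correspondence of valuations preserves arcs in Berkovich curves (§§3–4). It then preserves local degrees and, up to rounding, $p$-adic distances. For curves over number fields a Diophantine argument finishes the proof (§5). For surfaces over finite fields we recover pencils from the parity of class numbers (§6). Higher dimensions follow by induction (§7).

Recovering one-variable subfields, bounding degrees by Riemann–Hurwitz, and applying the fundamental theorem of projective geometry are ideas from Bogomolov's program [BT, OAI]. Producing a pencil from disjoint divisors is a known device [BPS]. Section 5 is in the spirit of the Hall–Ruzsa theorem on congruence-preserving sequences [Ha].

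## 2. Preliminaries

From now on all fields have characteristic ≠ 2. The prime field is $F_0$. *Constant* and *transcendental* refer to $F_0$ unless another base is indicated. The letter $\pi$ denotes a monic irreducible polynomial in $F_0[T]$. "Almost all" means all but finitely many.

The *twists* of $t$ are the elements $t^{p^n}$, $n\in\mathbb Z$, in characteristic $p$, and $t$ alone in characteristic zero. Twisting $t$ does not change $[r(t)]$ for $r\in F_0[T]$.

For a valuation $v$ of $K$, let $\Gamma_v$ be its value group and $Kv$ its residue field. Let $U^1_v\subset U_v\subset K^*/K^{*2}$ be the images of the principal units and of the units. The valuation is *Abhyankar* if $\dim K=\operatorname{rk}_{\mathbb Q}\Gamma_v+\dim Kv$. A *divisor of $K$* is an Abhyankar valuation with value group $\mathbb Z$ and residue characteristic ≠ 2. It is *geometric* if it is trivial on $F_0$.

**Theorem 2.1** ([GM1, Thm. 7.5, Cor. 7.8]). *Let $\alpha:K\to L$ be a Witt equivalence of infinite finitely generated fields. Then $\dim K=\dim L$, and having characteristic $0$, or characteristic $2$, is preserved.*

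*There is a bijection $\varphi$ between the Abhyankar valuations whose residue fields are not finite of characteristic 2, uniquely characterized by $\alpha(U_v^1)=U^1_{\varphi v}$. It preserves rational rank, dimension of the residue field, and coarsening.*

*If $Kv$ is infinite, then $\alpha(U_v)=U_{\varphi v}$, and $\alpha$ induces a Witt equivalence $\alpha_v:Kv\to L(\varphi v)$.*

In particular, $\varphi$ matches divisors and geometric divisors, and $\alpha$ preserves the parity of orders at them. All our statements about $\alpha$ also apply to $\alpha^{-1}$.

Besides standard facts on curves and surfaces, we use the following three results.

**(MB)** Moret-Bailly [MB, Thm. 1.3]. Let $V$ be a smooth geometrically integral variety over a global field $k$, let $v$ be a place, and let $\Omega\subset V(k_v)$ be open and nonempty. There are a finite separable extension $k'/k$, totally split at $v$, and a point of $V(k')$ lying in $\Omega$ under every $k$-embedding $k'\to k_v$.

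**(W)** Wirsing; see [Le, Thm. 1.3]. Fix a number field $l$, a finite set $S$ of places, distinct $c_1,\dots,c_n\in l$, and $d\geq1$. Let $m_S(\eta)$ and $N_S(\eta)$ be the contributions of the places over $S$, and of the remaining places, to the absolute logarithmic height sum $\sum_j h(1/(\eta-c_j))$. Thus $m_S+N_S=nh+O(1)$. For $\eta\ne c_j$ of degree at most $d$ over $l$,
$$m_S(\eta)\le(2d+1)h(\eta)+O(1).$$

**(H)** Hilbert irreducibility [FJ, Ch. 13], [Se, Ch. 3].

- (a) Let $N$ be finite over $F_1(s)$, with $F_1$ infinite and finitely generated. Given finitely many finite separable extensions of $N$, infinitely many places of $N/F_1$ are inert in all of them.
- (b) Let $l$ be a number field and $0\ne R\in l[T,U]$. For integers $a$ outside a set of density zero, every root of $R(a,U)$ in $l$ is the value at $a$ of a root of $R$ in $l(T)$.

In the next two lemmas $M$ is a finitely generated field.

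**Lemma 2.2.** *Let $t_1,\dots,t_r\in M$ be algebraically independent. For almost all $\pi$, the element $\pi(t_1)$ has odd order at some divisor trivial on $F_0(t_2,\dots,t_r)$.*

*Proof.* Complete the $t_j$ to a transcendence basis, and prolong the $\pi(t_1)$-adic valuation of the resulting rational subfield. For almost all $\pi$ the ramification index is $1$ or a power of the characteristic. ∎

**Lemma 2.3.** *Let $s,t\in M^i$ be transcendental, with $[\pi(s)]=[\pi(t)]$ for all $\pi$. Then $t$ is a twist of $s$.*

*Proof.* After twisting, $s,t\in M$ and $ds,dt\ne0$. Take a normal projective model of $M$ over its constant field $F$. For almost all $\pi$, the zero divisors of $\pi(s)$ and $\pi(t)$ are reduced and have no component among the poles of $s$ or $t$. By hypothesis they are then equal.

For two such polynomials $\pi\ne\pi'$ of the same degree $n$, we get
$$\pi(s)/\pi'(s)\in F^*\cdot\pi(t)/\pi'(t).$$
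This function has degree $n$ in both $s$ and $t$. Using two consecutive values of $n$ gives $F(s)=F(t)$. So $t=\gamma(s)$ with $\gamma\in\mathrm{PGL}_2(F)$, and $\gamma$ permutes the roots of almost every $\pi$.

In characteristic zero, $\gamma$ fixes infinitely many rational numbers, so $\gamma=1$. In characteristic $p$, every $a\in\overline{\mathbb F}_p$ of large degree $n$ satisfies $\gamma(a)=a^{p^j}$ or $a=\gamma(a)^{p^j}$ for some $0\le j\le n/2$. If $\gamma\ne1$, these equations have $O(p^{n/2})$ solutions in total, whereas there are asymptotically $p^n$ such $a$. So $\gamma=1$. ∎

## 3. Continuity in dimension two

In §§3–6, $\alpha:K\to L$ is a Witt equivalence and $\dim K=2$.

A *model* is a regular integral scheme, proper over $\mathbb Z[1/2]$, with the given function field. Models exist, and any two are dominated by a third. By blowing up closed points one can make any divisor of $K$ appear as a curve, and make the divisors of finitely many functions have simple normal crossings (SNC) support [Liu, Chs. 8–9].

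Let $\mathcal F(K)$ be the set of Abhyankar valuations with finite residue field of odd characteristic. Their value groups are isomorphic to $\mathbb Z^2$. Those of rank two are the *flags* $(C,x)$, composed of a divisor $C$ and a place $x$ of its residue field. Write $\hat u$ for the rank one coarsening of $u\in\mathcal F(K)$. The map $\varphi$ commutes with $u\mapsto\hat u$.

Topologize $\mathcal F(K)$ by the injection $u\mapsto U_u^1$ into the product space $\{0,1\}^{K^*/K^{*2}}$. Then $\varphi:\mathcal F(K)\to\mathcal F(L)$ is a homeomorphism.

Let $J$ be the compact space of group orders on $\mathbb Z^2$ in which both basis vectors are positive. Each such order refines the preorder given by a unique weight $(1-r,r)$. This defines a continuous surjection $\rho:J\to[0,1]$, which is therefore a quotient map. Its fibres have two points over rationals in $(0,1)$ and one point elsewhere. The image of any nonempty open set contains an interval.

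An *edge* $e=(z;a,b)$ is a closed point $z$ of a model together with regular parameters $a,b$. Each order in $J$ defines a monomial valuation in $a,b$, with value group $\mathbb Z^2$ and residue field $\kappa(z)$. Let $J_e\subset\mathcal F(K)$ be the set of these valuations. Every flag lies in some $J_e$.

Every nonzero element of $\mathcal O_z$ is a finite sum of distinct monomials $a^ib^j$ with unit coefficients, by Dickson's lemma and faithful flatness of completion. This has two consequences.

- **(E1)** A valuation centred at $z$, for which $a$ and $b$ have rationally independent values, lies in $J_e$.
- **(E2)** For $f\in K^*$, locally on $J$ there are fixed $c\in\mathcal O_z^*$ and $i,j\in\mathbb Z$ such that $f/(ca^ib^j)$ is a principal unit.

By (E2), the bijection $J\to J_e$ is continuous, hence a homeomorphism.

**Proposition 3.1.** *For each edge $e$ of $K$ there are finitely many edges $e_j$, at distinct points of one model of $L$, with $\varphi(J_e)\subset\bigsqcup_jJ_{e_j}$. The model may be chosen to dominate any given one.*

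*Proof.* Let $e=(z;a,b)$, and choose $c\in\mathcal O_z^*$ with nonsquare residue. The classes $[a],[b],[c]$ are independent modulo $U_u^1$ for every $u\in J_e$. Choose representatives of their images under $\alpha$, and a model of $L$ on which the union of the supports of their divisors is SNC.

Let $y$ be the centre of $\varphi u$. The three representatives generate $(L^*/L^{*2})/U^1_{\varphi u}$, a group of order 8, so their values generate $\Gamma_{\varphi u}/2\cong(\mathbb Z/2)^2$. Each representative is a unit at $y$ times a monomial in local equations of the components through $y$. Hence $y$ is one of the finitely many crossing points, and the two local equations have rationally independent values. Apply (E1). ∎

**Corollary 3.2.** *For every flag $u$ we have $\alpha(U_u)=U_{\varphi u}$.*

*Proof.* Let $u\in J_e$. By (E2), $[f]\in U_u$ if and only if the exponents $i,j$ at $u$ are both even. This holds if and only if $f$ has even order at $\hat u'$ for all flags $u'\in J_e$ near $u$. Indeed, primitive integer weights with slopes in any interval take all three nonzero values modulo 2.

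By Proposition 3.1 and continuity, this last condition for $\alpha[f]$ at $\varphi u$ implies it for $[f]$ at $u$. The converse follows by symmetry. ∎

## 4. Curves over global fields

Let $k\subset K$ and $l\subset L$ be relatively algebraically closed global subfields. A divisor is *horizontal* if it is trivial on $k$, respectively $l$. A flag is horizontal if its divisor is.

In this section we assume that $\alpha$ is *fibred over $(k,l)$*, meaning that $\varphi$ matches horizontal divisors. In characteristic zero this holds for the constant fields, by Theorem 2.1.

In characteristic $p$ we may replace $k,K$ by $k',Kk'$ for a finite purely inseparable extension $k'/k$, and likewise for $l,L$. This does not change square classes, valuations, finite residue fields or separable degrees. So we may assume $K=k(X)$ and $L=l(Y)$, with $X,Y$ smooth, projective and geometrically connected. We use only models that map to the complete curve of $k$, respectively $l$.

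Let $v$ be a finite place of $k$ with residue field of odd order $q_v$. A horizontal flag $x$ over $v$ is a closed point of $X\otimes k_v$. Let $d(x)$ be its separable degree over $k_v$. For a closed point $P$ of $X$,
$$\sum_{x\text{ on }P,\ x\mid v}d(x)=[k(P):k]_{\rm sep}.\tag{4.1}$$

Let $X_v$ be the Berkovich analytification of $X\otimes k_v$. Let $X_v^\flat$ consist of its points of types 2 and 3 together with the horizontal flags. Define a surjection $\beta:\mathcal F(K)\to\bigsqcup_vX_v^\flat$ by $\beta(u)=u$ for horizontal flags and $\beta(u)=\hat u$ otherwise. We use the following standard facts [Be, Ch. 4], [BN].

- **(B1)** $X_v$ is connected and locally arcwise connected.
- **(B2)** For each edge $e$, we have $\beta|_{J_e}=\gamma_e\circ\rho$ for an arc $\gamma_e$ in some $X_v$. Every arc with endpoints in $X_v^\flat$ lies in the skeleton of an SNC pair, so it is a finite concatenation of subarcs of such arcs $\gamma_e$.
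- **(B3)** A separable closed point has a neighbourhood that is an open disc over its residue field.
- **(B4)** Given a smooth model at $v$, the space $X_v$ is uniquely arcwise connected. Let $\xi_v$ be the point defined by the special fibre. The components of $X_v\setminus\{\xi_v\}$ are the residue classes $\mathbb D_z$ of the closed points $z$ of that fibre. Each is an open unit disc over the unramified extension $k_z/k_v$ of degree $\deg z$.

**Lemma 4.1.** *The map $\varphi$ induces a bijection $v\mapsto\varphi v$ between places of odd residue characteristic, and bijections $X_v^\flat\to Y_{\varphi v}^\flat$ carrying arcs homeomorphically onto arcs.*

*Proof.* The map $\varphi$ respects the fibres of $\beta$, so it descends to a bijection $\bigsqcup X_v^\flat\to\bigsqcup Y_w^\flat$. By Proposition 3.1 and (B2), the map $\beta\varphi$ is continuous on $J_e$. It is constant on the fibres of $\rho$. Hence $\varphi\circ\gamma_e$ is continuous. Now use (B1), (B2) and symmetry. ∎

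**Proposition 4.2.** *The map $\varphi$ preserves the separable degrees of closed points, and $d(\varphi x)=d(x)$ for every horizontal flag $x$.*

*Proof.* The separable degree of $P$ is the maximum, over $v$, of the number of flags on $P$ over $v$, because totally split places exist. Lemma 4.1 gives the first assertion.

Let $x$ lie over $v$, and put $m=d(x)$. After purely inseparable extensions, $x$ and $\varphi x$ are separable points. By (B3), choose a small open disc $\Delta'$ around $\varphi x$, defined over its residue field, which is a component of $Y_{\varphi v}\setminus\{\zeta\}$ for a point $\zeta$ of type 2. Every horizontal flag in $\Delta'$ has $d\ge d(\varphi x)$.

Let $\Delta$ be the component of $X_v\setminus\{\varphi^{-1}\zeta\}$ containing $x$. It is open and arcwise connected, so $\varphi(\Delta\cap X_v^\flat)\subset\Delta'$ by Lemma 4.1.

View $x$ as a $k_v$-point of the smooth variety $\operatorname{Sym}^mX$. By Krasner's lemma, it has a neighbourhood consisting of closed points of degree $m$ lying in $\Delta$. Apply (MB) to this neighbourhood. We obtain an effective divisor on $X_{k'}$. Let $P\in X$ lie under a point of its support.

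All flags on $P$ over $v$ lie in $\Delta$ and have $d\le m$. If there are $n$ of them, (4.1) gives
$$n\,d(\varphi x)\le[l(\varphi P):l]_{\rm sep}=[k(P):k]_{\rm sep}\le nm.$$
The reverse inequality follows by symmetry. ∎

Spread $X,Y$ out to smooth projective families $\mathcal X,\mathcal Y$ over almost all places. Let $x\ne x_0$ be horizontal flags in $\mathbb D_z$, with $x_0$ rational over $k_z$. Put
$$\delta(x,x_0)=v(T(x)),$$
where $T$ is a coordinate on $\mathbb D_z$ vanishing at $x_0$, and $v(k^*)=\mathbb Z$.

**Proposition 4.3.** *For almost all $v$ the following hold.*

1. *There is a degree-preserving bijection $z\mapsto\varphi z$ between the closed points of the fibres at $v$ and $\varphi v$, compatible with reduction of horizontal flags.*
2. *$q_v=q_{\varphi v}$.*
3. *In characteristic zero, $\lceil\delta(\varphi x,\varphi x_0)\rceil=\lceil\delta(x,x_0)\rceil$.*

*Proof.* Fix three distinct closed points of $X$. For almost all $v$ their reductions are disjoint, and so are the reductions of their images. Choose a flag over $v$ on each. Then $\xi_v$ is the unique point common to the three arcs joining these flags in pairs, and the same holds on $Y$. Hence $\varphi\xi_v=\xi_{\varphi v}$, and $\varphi$ matches residue classes.

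By Hensel's lemma, horizontal flags are dense among the $k_z$-points of $\mathbb D_z$. In particular, $\deg z$ is the minimum of $d(x)$ on $\mathbb D_z$. Proposition 4.2 now gives (1).

The two fibres therefore have equally many points over the extensions of degree $n$ of their base fields, for every $n$. The Weil bound gives (2).

For (3), parametrize the arc $[\xi_v,x_0]$ by $[0,\infty]$, using the valuation of the radius. The arc $[\xi_v,x]$ leaves it at parameter $\delta(x,x_0)$. The departure points of flags with $d(x)=\deg z$ are exactly $1,2,3,\dots$. So $\varphi$ gives an increasing homeomorphism of $[0,\infty]$ that preserves the set of positive integers. It therefore fixes each of them. ∎

## 5. Curves over number fields

**Theorem 5.1.** *If $\operatorname{char}K=0$ and $\dim K=2$, then $\alpha$ is induced by an isomorphism $K\to L$.*

*Proof.* Let $k,l$ be the constant fields. We work with $\mathcal X,\mathcal Y$ away from a finite set $S$ of rational primes, enlarged when necessary. By Proposition 4.3, $\varphi$ is a bijection between their closed points that preserves the orders of residue fields.

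Fix a nonconstant $f\in K$ of degree $d$. We may assume that it defines a finite morphism from $\mathcal X$ to $\mathbb P^1$. Let $A$ be the set of integers $a\ge2$ that are not branch values. For $a\in A$ put
$$D_a=\varphi(f^{-1}(a)).$$
These are pairwise disjoint reduced divisors on $Y$, of degree $d$ by Proposition 4.2. For closed points $z$ of $\mathcal X$,
$$\varphi z\in\overline{D_a}\iff f(z)=a\ \text{ in }\kappa(z).\tag{5.1}$$
We shall show that the $D_a$ are the fibres of a function. View them as $l$-points of $\operatorname{Sym}^dY$, with a fixed projective embedding.

**Step 1: congruences.** Fix $b\in A$. For almost all primes $p$, the reductions of $D_b$ above $p$ are reduced. If $a\equiv b\pmod p$, the reductions of $D_a$ have the same supports by (5.1), and the same degree. So, for $p$ outside a finite set depending only on $b$,
$$a\equiv b\pmod p\ \Longrightarrow\ D_a\equiv D_b\ \text{ at every place above }p.\tag{5.2}$$

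**Step 2: $h(D_a)=O(\log a)$.** Fix a nonconstant $y\in L$. Choose distinct integers $c_1,\dots,c_{2d+2}$ such that the fibres $y^{-1}(c_j)$ are reduced and avoid the images under $\varphi$ of the poles of $f$. Choose $0\ne r\in\mathbb Z[T]$ such that $r(f)$ vanishes on every $\varphi^{-1}(y^{-1}(c_j))$.

Enlarge $S$ so that the $c_j$ remain distinct outside $S$, and $y$ is finite on $\mathcal Y$ and étale above the $c_j$.

Let $r(a)\ne0$, and let $Q\in D_a$ with $y(Q)\ne\infty$. Then $y(Q)\ne c_j$ for all $j$. Let $\varphi x$ be a flag on $Q$ over $w=\varphi v$, outside $S$. Write $w$ also for the corresponding valuation of $l(Q)$, normalized by $w(l^*)=\mathbb Z$.

Suppose $w(y(Q)-c_j)>0$, which happens for at most one $j$. Then $y-c_j$ is a coordinate on the residue class of $\varphi x$, and it vanishes at a rational point $\varphi x_0$ of this disc. On the residue class of $x$, the function $r(f)$ is bounded by 1 and vanishes at $x_0$. Hence $\delta(x,x_0)\le v(r(a))$. The right side is an integer, so Proposition 4.3(3) gives
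$$w(y(Q)-c_j)=\delta(\varphi x,\varphi x_0)\le v(r(a)).$$

Count the archimedean places as lying over $S$. Summing over the other places and using $q_v=q_w$, we get $N_S(y(Q))=O(\log a)$. By (W),
$$h(y(Q))\le N_S(y(Q))+O(1)=O(\log a).$$
Since $y$ is finite, functoriality of heights gives the claim.

**Step 3: there is a morphism $\Psi:\mathbb P^1_l\to\operatorname{Sym}^dY$ with $\Psi(a)=D_a$ for all $a\in A$.**

Some homogeneous coordinate $X_0$ is nonzero at $D_a$ for all $a$ in a set $A_1$ of positive upper density. Fix another coordinate $X_i$, and put $u_a=(X_i/X_0)(D_a)$ for $a\in A_1$.

Choose $I\subset A_1$ with $m^2$ elements. There is a nonzero $R\in l[T,U]$, of degree at most $m$ in each variable, with $R(b,u_b)=0$ for all $b\in I$. By (5.2), outside a fixed finite set of primes, $R(a,u_a)$ vanishes modulo every place above any $p$ dividing $\prod_{b\in I}(a-b)$. If $R(a,u_a)\ne0$, then
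$$\sum_{b\in I}\log\operatorname{rad}(a-b)-O(1)\le h(R(a,u_a))\le Cm\log a+O(1).$$
By Step 2, $C$ is independent of $m$. The $O(1)$ terms are independent of $a$.

The integers $n$ with $\operatorname{rad}(n)\ge n^{1/2}$ have density one, because the sum of the reciprocals of the powerful numbers converges. So, outside a set of density zero, the left side is at least $\frac{m^2}2\log a-O(1)$. Taking $m>2C$ gives $R(a,u_a)=0$ for all $a\in A_1$ outside a set of density zero.

Apply this to each coordinate and use (H)(b). By the pigeonhole principle there is a morphism $\Psi$ with $\Psi(a)=D_a$ on a set $A_2$ of positive upper density.

For any $b\in A$, infinitely many primes divide some $a-b$ with $a\in A_2\setminus\{b\}$. At almost all of these primes, $\Psi(b)\equiv\Psi(a)=D_a\equiv D_b$. Hence $\Psi(b)=D_b$.

**Step 4: there is $g\in L$ with $g^{-1}(a)=D_a$ for all $a\in A$.**

Let $Z\subset Y\times\mathbb P^1$ be the relative divisor defined by $\Psi$. It is reduced because the $D_a$ are reduced. It is finite over $Y$ because they are disjoint.

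Suppose its degree over $Y$ exceeds one. Then over some closed point $Q$ it has two distinct points with coordinates $\lambda,\mu\in\overline{\mathbb Q}$. Take a large prime $p$ that splits completely in $l(Q)(\lambda,\mu)$, and a place above it. At this place $\lambda\equiv a$ and $\mu\equiv b$ for some incongruent $a,b\in A$. The reduction of $Q$ lies on both $\overline{D_a}$ and $\overline{D_b}$, contradicting (5.1). So $Z$ is the graph of a function $g$.

**Step 5: conclusion.** Call a closed point *prime* if its residue field is a prime field. Prime points are Zariski dense, and $\varphi$ matches them.

Call $f\in K$ and $g\in L$ *matched* if $f(z)=g(\varphi z)$ for all prime points $z$ outside a proper closed subset. This notion is symmetric in $K$ and $L$, because $\varphi$ matches both fibres and horizontal curves. By density, the matched pairs form the graph of an isomorphism between subrings.

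By (5.1) and Step 4, every nonconstant element of $K$ is matched. By symmetry, so is every nonconstant element of $L$. These elements generate the two fields as rings, so we obtain an isomorphism $\sigma:K\to L$.

Let $f'\in L$ represent $\alpha[f]$. For a prime point $z$ in a suitable dense open set, choose a flag $x$ reducing to $z$ with $d(x)=1$. Then
$$f(z)\text{ is a square}\iff[f]\in U_x^1\iff[f']\in U^1_{\varphi x}\iff f'(\varphi z)\text{ is a square}.$$
So $f'\sigma(f)$ takes square values at all prime points of a dense open set. By (H)(a) and Chebotarev's theorem, it is a square. ∎

## 6. Surfaces over finite fields

Now let $K$ and $L$ have positive characteristic. For transcendental $t$, let $V(t)$ be the set of divisors that are nontrivial on $F_0(t)$.

**Proposition 6.1.** *For every relatively algebraically closed global subfield $k\subset K$ there is such a subfield $l\subset L$ for which $\alpha$ is fibred over $(k,l)$.*

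*Proof.* Choose a transcendental $t\in k$. The *label* of $w\in\varphi V(t)$ is the place of $F_0(t)$ under $\varphi^{-1}w$.

Choose distinct $\pi_1,\pi_2,\pi_3$ of even degree, and $h_j\in L$ representing $\alpha[\pi_j(t)]$. At any divisor of $K$, at most one $\pi_j(t)$ has odd order. So the same is true of the $h_j$. Choose a model $\mathcal S$ of $L$ on which the union of the supports of their divisors is SNC.

**(a) Every divisor $E$ exceptional over $\mathcal S$ lies in $\varphi V(t)$.**

Let $y$ be its centre. If two of the $h_j$ had odd order along curves through $y$, both would have odd order along the blowup of $y$, which is impossible. So two of them, say $h_1$ and $h_2$, are squares times units at $y$. Their residue classes at $E$ are constant.

For a global function field $M$ with constant field $F_M$, let $\operatorname{Sel}(M)$ be the group of square classes having even order at every place. There is an exact sequence
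$$0\to F_M^*/F_M^{*2}\to\operatorname{Sel}(M)\to\operatorname{Pic}(M)[2]\to0.$$
The residue field of $E$ is rational over a finite field, so its group $\operatorname{Sel}$ has order two. By Corollary 3.2, the same holds for the residue field $M$ of $\varphi^{-1}E$. Thus $M$ has odd class number.

Suppose $\varphi^{-1}E\notin V(t)$. Then the residue $\bar t$ is transcendental, and $\pi_1(\bar t),\pi_2(\bar t)$ lie in $\operatorname{Sel}(M)$. They are therefore constants times squares. For some $c\in F_M^*$, the field $M$ contains
$$M_0=F_M\bigl(\bar t,\sqrt{c\,\pi_1(\bar t)\pi_2(\bar t)}\bigr).$$
The class of $\pi_1(\bar t)$ in $M_0$ is a nonconstant element of $\operatorname{Sel}(M_0)$. So $M_0$ has even class number. But its class number divides that of $M$, since its Jacobian is an isogeny factor of the Jacobian of $M$. This contradiction proves (a).

**(b) Two curves on $\mathcal S$ that belong to $\varphi V(t)$ and meet have the same label.**

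After blowups, the curves are joined by a chain of transversal crossings whose intermediate curves are exceptional. Consider the edge $e$ at one of these crossings. By (a), $\hat u\in\varphi V(t)$ for every flag $u\in J_e$.

Apply Proposition 3.1 to $\alpha^{-1}$, using a model of $K$ on which $t$ is a morphism. It shows that the place of $F_0(t)$ under $\varphi^{-1}u$ is a locally constant function of $u\in J_e$. For a flag $u$, this place is the label of $\hat u$. So the function descends through $\rho$ to $[0,1]$, and is constant. This proves (b).

**(c) Construction of $l$.**

The group $\operatorname{Pic}(\mathcal S)$ is finitely generated. Hence only finitely many square classes have even order along all curves of $\mathcal S$. By Lemma 2.2, the classes $[\pi(t)]$ with $\deg\pi$ even form an infinite set. So for infinitely many such $\pi$, the class $\alpha[\pi(t)]$ has odd order along a curve $C_\pi$. This curve has label $\pi$.

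By (b), the $C_\pi$ are pairwise disjoint. A relation among them in $\operatorname{Pic}(\mathcal S)$ gives a nonconstant $g$ with $\operatorname{div}g=\sum n_\pi C_\pi$. Its zeros and poles are disjoint, so $g$ is a morphism $\mathcal S\to\mathbb P^1$.

Every exceptional divisor lies in $V(g)$. A curve outside $V(g)$ meets both the zeros and the poles of $g$, so by (b) it lies outside $\varphi V(t)$. Thus $\varphi V(t)\subset V(g)$.

By symmetry, $V(t)\subset\varphi^{-1}V(g)\subset V(t_1)$ for some transcendental $t_1\in K$. Lemma 2.2 shows that $t$ and $t_1$ are algebraically dependent. Hence $V(t)=V(t_1)$, and both inclusions are equalities. Take $l$ to be the relative algebraic closure of $F_0(g)$. ∎

**Proposition 6.2.** *For every divisor $C$ of $K$, the equivalence $\alpha_C$ is induced by an isomorphism $\sigma_C$ of residue fields, which induces $\varphi$ on places.*

*Proof.* Let $M,M'$ be the residue fields of $C$ and $\varphi C$. The divisor $C$ is horizontal for some $k$, and its closure is regular at almost all points. By Propositions 6.1 and 4.3, the places $x$ of $M$ and $\varphi x$ of $M'$ have residue fields of equal order for almost all $x$.

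The constant field of a global function field is the largest finite field that embeds in almost all its residue fields. So $M$ and $M'$ have constant fields of equal order. The same argument for $k$ and $l$ shows that $K$ and $L$ have isomorphic constant fields $\mathbb F_q$. Degrees of places are taken over $\mathbb F_q$ below.

Let $\tau\in M\setminus M^p$. There are infinitely many divisors of $K$ with constant field $\mathbb F_q$, for example smooth ample curves on a model [Po]. Choose three of them, $C_0,C_1,C_\infty$, and an exceptional divisor $E$, with $C,C_0,C_1,C_\infty,E$ all distinct. By weak approximation choose $t\in K$ such that:

- its residue at $C$ is $\tau$;
- its value on $C_a$ is $a$, for $a=0,1,\infty$;
- its residue at $E$ generates that rational residue field over its constants.

The relative algebraic closure $k$ of $\mathbb F_q(t)$ embeds in the residue field of $E$. So it is a constant extension of $\mathbb F_q(t)$, and therefore $k=\mathbb F_q(t)$.

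Let $l$ correspond to $k$. By Proposition 4.3(2), the curve of $l$ has $q^n+O(1)$ points over $\mathbb F_{q^n}$. By Weil's theorem it has genus zero, so $l$ is rational. The places $\varphi0,\varphi1,\varphi\infty$ have degree one, because their residue fields embed in the constant fields of the divisors $\varphi C_a$. Write $l=\mathbb F_q(t')$, with these places at $t'=0,1,\infty$.

Let $\tau'\in M'\setminus M'^p$ be a twist of the residue of $t'$. Proposition 4.2 gives, for $a=0,1,\infty$ and all places $x$ of $M$,
$$\operatorname{mult}_x(\tau^*a)\,\deg x=\operatorname{mult}_{\varphi x}(\tau'^*a)\,\deg\varphi x.\tag{6.1}$$
Taking $\tau$ to be a uniformizer at $x$ shows $\deg\varphi x\le\deg x$. By symmetry, equality holds for every $x$. Now (6.1) says
$$\varphi(\operatorname{div}\tau)=\operatorname{div}\tau',\qquad\varphi(\operatorname{div}(1-\tau))=\operatorname{div}(1-\tau').\tag{6.2}$$
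Taking $p$-th powers, we obtain such a $\tau'$ for every nonconstant $\tau$.

By (6.2) and symmetry, $\varphi$ induces a group isomorphism $\theta:M^*/F_M^*\to M'^*/F_{M'}^*$. Since $a-b=a(1-b/a)$, it carries projective lines onto projective lines. By the fundamental theorem of projective geometry, $\theta$ comes from a semilinear bijection $\sigma_C$, unique once we require $\sigma_C(1)=1$.

For fixed $a\neq0$, the maps $b\mapsto\sigma_C(ab)$ and $b\mapsto\sigma_C(a)\sigma_C(b)$ induce the same collineation and agree at $1$. They are equal, so $\sigma_C$ is a field isomorphism. It induces $\varphi$ on principal divisors, hence on places.

Finally, $\alpha_C[a]$ and $[\sigma_Ca]$ are local squares at the same places. They are equal by Chebotarev's theorem. ∎

For a Witt equivalence between fields of equal characteristic, call $t^\sharp\in L^i$ a *partner* of a transcendental $t\in K^i$ if $t^\sharp$ is transcendental and
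$$\alpha[r(t)]=[r(t^\sharp)]\qquad\text{for all }0\ne r\in F_0[T].$$
By Lemma 2.3, if one partner exists, the partners are exactly its twists.

**Proposition 6.3.** *Every transcendental $t\in K$ has a partner.*

*Proof.* Let $k$ be the relative algebraic closure of $F_0(t)$, and let $l$ correspond to it. Take a horizontal divisor $C$, and embed $k,l$ in the residue fields $M,M'$. Put
$$k_1=\sigma_C(k)^i\cap M',\qquad k_2=l^i\cap M'.$$
The field $M'$ is separable over both. By Lemma 4.1, restriction to $k_1$ and restriction to $k_2$ define the same partition of the places of $M'$.

We claim $k_1=k_2$. Let $\Sigma$ be a nonempty finite union of classes of the partition, containing all places ramified over either field. If $f\in k_1$ is a unit on $\Sigma$, its divisor is the pullback of a degree zero divisor of $k_2$. The class group and the constant field are finite, so a positive power of $f$ lies in $k_2$.

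Now let $f\in k_1$ be nonconstant with $f\equiv1$ on $\Sigma$. The preceding remark applies to $f$ and to $1+f$. Any $k_2$-embedding $\iota$ of $M'$ into an algebraic closure therefore satisfies
$$\iota f=\zeta f,\qquad 1+\zeta f=\zeta'(1+f)$$
for roots of unity $\zeta,\zeta'$. This forces $\zeta=1$, so $f\in k_2$. Such $f$ generate $k_1$. The claim follows by symmetry.

Thus $\sigma_C$ gives an isomorphism $k^i\to l^i$ inducing $\varphi$ on places. For $f\in k^*$, the square class of $\sigma_Cf$ in $l^i$ is independent of $C$, since the set of places at which it is a square is. So $\alpha[f]\cdot[\sigma_Cf]$ has trivial residue at every horizontal divisor of $L$. It is trivial by (H)(a). Hence $\sigma_Ct$ is a partner of $t$. ∎

## 7. Gluing and induction

In this section $K,L$ have transcendence degree $n\ge2$ over the prime field. Until the final proof we assume:

**(D)** For every geometric divisor $v$, the equivalence $\alpha_v$ is induced by an isomorphism $\sigma_v$ between the perfect closures of the residue fields.

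In particular, the characteristics agree.

**Lemma 7.1.** *Let $t\in K^i$ be transcendental, and let $v$ be a geometric divisor.*

1. *Suppose $\pi_1\ne\pi_2$ have even degree, and both classes $\alpha[\pi_j(t)]$ lie in $U_{\varphi v}$ and have nonconstant residue classes. Then $v$ is trivial on $F_0(t)$.*
2. *If $t$ has a partner, then $v$ is trivial on $F_0(t)$ if and only if $\varphi v$ is trivial on $F_0(t^\sharp)$.*
3. *Partners of two algebraically independent elements are algebraically independent.*

*Proof.* (1) At any place of $F_0(t)/F_0$, one of the $\pi_j(t)$ is a square times a unit with constant residue. If $v$ restricted to such a place, applying $\sigma_v$ would contradict the hypothesis.

(2) Suppose $\varphi v$ is trivial on $F_0(t^\sharp)$. Lemma 2.2, applied in its residue field, supplies $\pi_1,\pi_2$ as in (1). The converse is symmetric.

(3) For independent $s,t$, choose $v$ trivial on $F_0(s)$ but not on $F_0(t)$, and apply (2). ∎

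We use the following construction. Given finitely many geometric divisors $w_j$ of $L$, choose by weak approximation $s_1,\dots,s_{n-1}\in L$ whose residues are algebraically independent at each $w_j$. Let $N$ be the relative algebraic closure of $F_0(s_1,\dots,s_{n-1})$ in $L$.

After a finite purely inseparable extension of $N$ and $L$, we have $L=N(Y)$ for a smooth projective geometrically connected curve $Y$. The $w_j$ are closed points of $Y$. Spread $Y$ out over a smooth $F_0$-variety $B$ with function field $N$. For each codimension one point $b\in B$, the fibre $Y_b$ defines a geometric divisor $w_b$ of $L$. We may shrink $B$ freely.

**Proposition 7.2.** *If (D) holds and $\dim K\ge3$, every transcendental $t\in K$ has a partner.*

*Proof.* By Lemma 2.2, choose $\pi_1\ne\pi_2$ of even degree at least six such that representatives $h_j$ of $\alpha[\pi_j(t)]$ have odd order at geometric divisors $w_j$. Apply the construction to $w_1,w_2$. Each $h_j$ is geometrically a nonsquare on $Y$, and after shrinking $B$ the same holds on every $Y_b$.

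Let $\widetilde Y$ be the double cover defined by $\sqrt{h_1}$. After a further purely inseparable extension and shrinking, it too spreads out to a smooth projective family over $B$. Let $G/F_0$ be the smooth projective curve $U^2=\pi_1(T)$. Its genus is at least two.

Let $\mathcal H\to B$ be the scheme of nonconstant separable morphisms from the fibres of $\widetilde Y$ to $G$ that commute with the two involutions. Its points correspond to pairs $(g,u)$ of functions on a fibre of $Y$, with $g$ separating and $\pi_1(g)=h_1u^2$.

Riemann–Hurwitz bounds the degrees of these morphisms, so $\mathcal H$ is of finite type. The pullback of the tangent bundle of $G$ has negative degree, so $\mathcal H\to B$ is unramified. After shrinking $B$, it is finite étale, possibly empty.

Let $g_1,\dots,g_m\in L$ be the functions given by the sections of $\mathcal H\to B$. Suppose none is a partner of $t$. Then there are $r_i\in F_0[T]$ and nonsquares $e_i\in L$ with
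$$[e_i]=\alpha[r_i(t)]\,[r_i(g_i)].$$

The field $F_0(s_1,\dots,s_{n-2})$ is infinite because $\dim L\ge3$. By (H)(a), we can choose $b$ inert in every component of $\mathcal H$, and such that every $e_i$ has nonsquare residue at $w_b$. Indeed, an $e_i$ that is geometrically a nonsquare stays so after shrinking $B$. Any other $e_i$ is a square times some $c\in N$, and we require $b$ to be inert in $N(\sqrt c)$.

Let $v=\varphi^{-1}w_b$. By Lemma 7.1(1), $v$ is trivial on $F_0(t)$. Put $g=\sigma_v(\bar t)$. Then $[\pi_1(g)]=[\bar h_1]$, so $g$ is transcendental over $\kappa(b)$. After twisting, $g$ is a separating element of $\kappa(b)^i(Y_b)$.

It therefore defines a $\kappa(b)^i$-point of the étale scheme $\mathcal H_b$, hence a $\kappa(b)$-point. By inertness this point lies on a section. So $g=\bar g_i$ for some $i$. Then $\bar e_i$ is a square, a contradiction. ∎

**Proposition 7.3.** *If (D) holds and every transcendental element of $K$ has a partner, then $\alpha$ is induced by a field embedding $K\to L^i$.*

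*Proof.* Let $A\subset K$ be a finite set of transcendental elements. Choose partners in $L$, and let $\Lambda\subset L^*$ be the group they generate.

Apply the construction to the components of the divisors of these generators on a normal projective model of $L$. Every transcendental element of $\Lambda$ then has nonzero divisor on $Y$. All these divisors are supported on one finite set. Shrink $B$ so that the closures of its points are disjoint and the generators have no vertical zeros or poles.

For $w=w_b$, every transcendental element of $\Lambda$ now has transcendental residue. In particular, reduction is injective on $\Lambda$, and hence on the group of all twists of elements of $\Lambda$.

Put $v=\varphi^{-1}w$. By Lemma 7.1(2), each $t\in A$ has transcendental residue $\bar t$. By Lemma 2.3 in the residue field, $\sigma_v(\bar t)$ is a twist of the residue of $t^\sharp$. So there is a unique partner $\sigma_A(t)$ whose residue is $\sigma_v(\bar t)$.

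The map $\sigma_A$ preserves all multiplicative relations among elements of $A$, because reduction is injective. It also satisfies $\sigma_A(1+t)=1+\sigma_A(t)$ when $t,1+t\in A$, because both sides are partners of $1+t$ with the same residue.

In characteristic zero, $\sigma_A(t)$ is independent of all choices. In characteristic $p$, fix $t_0$ and a partner $g_0$. Take only sets $A$ containing $t_0$, and compose $\sigma_v$ with a power of Frobenius so that $\sigma_A(t_0)=g_0$.

Let $t$ be algebraically independent of $t_0$. Suppose two choices, each with $t,t_0t\in A$, give $t$ the values $g$ and $g^{p^j}$. Then $g_0g$ and $g_0g^{p^j}$ are both partners of $t_0t$, so
$$g_0g^{p^j}=(g_0g)^{p^m}$$
for some $m$. By Lemma 7.1(3), $m=j=0$.

Every transcendental element is a quotient of two elements each independent of $t_0$. Hence $\sigma_A(t)$ is independent of all choices once $A$ is large enough. Call this value $\sigma(t)$.

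Transcendental elements generate $K^*$, and $\sigma$ preserves their multiplicative relations. So $\sigma$ extends to a homomorphism $K^*\to(L^i)^*$, which induces $\alpha$. Put $\sigma(0)=0$.

We have $\sigma(a+b)=\sigma(a)+\sigma(b)$ whenever $a/b$ is transcendental. If $a/b$ is a nonzero constant, choose $s$ with $s/b$ transcendental. Then
$$\sigma(a+b)+\sigma(s)=\sigma(a+b+s)=\sigma(a)+\sigma(b+s)=\sigma(a)+\sigma(b)+\sigma(s).$$
So $\sigma$ is additive. ∎

**Proof of Theorem 1.1.** The field $L$ is infinite, since $K^*/K^{*2}$ is. By Theorem 2.1, $\dim L=\dim K$ and $\operatorname{char}L\ne2$. We argue by induction on the dimension.

In dimension two and characteristic zero, existence is Theorem 5.1. In dimension two and positive characteristic, Propositions 6.2 and 6.3 give the hypotheses of Proposition 7.3. In dimension at least three, (D) holds by induction, and Proposition 7.2 supplies partners.

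In the last two cases we obtain embeddings $\sigma:K^i\to L^i$ and $\sigma':L^i\to K^i$ inducing $\alpha$ and $\alpha^{-1}$. By Lemma 2.3, $\sigma\sigma'$ sends each transcendental element to one of its twists. Its image is a perfect field, so it contains every transcendental element. Hence $\sigma$ is surjective.

For uniqueness, consider an automorphism of $K^i$ that is trivial on square classes. By Lemma 2.3, it sends each transcendental element to a twist. In characteristic zero it is therefore the identity. In characteristic $p$, write it as $t\mapsto t^{p^{j(t)}}$. For algebraically independent $s,t$, multiplicativity gives $j(s)=j(st)=j(t)$. The transcendence degree is at least two, so $j$ is constant, and the automorphism is a power of Frobenius. ∎
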